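# Analytic circle actions with nonzero Euler number are geometric or deform smoothly into PSL(2,ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify real-analytic actions of closed surface groups on the circle with nonzero Euler number, up to deformation through $C^\infty$ actions. Apart from the geometric actions, which were shown to be rigid by Bowden and Mann, the Euler number is a complete invariant. In particular, these actions lie in finitely many path components of the smooth representation space, and we count them.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $\Gamma=\pi_1\Sigma$. An *action* is a point of $\mathcal R=\mathrm{Hom}(\Gamma,\mathrm{Diff}^\infty_+(S^1))$, which we give the $C^\infty$ topology. Write $\rho\sim\rho'$ if $\rho$ and $\rho'$ are joined by a path in $\mathcal R$. An action is *Möbius* if its image lies in $\mathrm{PSL}(2,\mathbb R)$. It is *geometric* if it is semi-conjugate to an embedding of $\Gamma$ as a lattice in a finite cover of $\mathrm{PSL}(2,\mathbb R)$.

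**Deformation Theorem.** *A real-analytic action with nonzero Euler number is either geometric or joined to a Möbius action by a path in $\mathcal R$.*

**Component Count.** *Let $0<|e|<2g-2$. The real-analytic actions with Euler number $e$ meet exactly $k^{2g}+1$ path components of $\mathcal R$ if $k=(2g-2)/|e|$ is an integer, and exactly one otherwise.*

### 1.1. Motivation

Goldman [Go] proved that the Euler number classifies the components of the space of Möbius actions. Actions with $|e|=2g-2$ are smoothly conjugate to Möbius actions, by Matsumoto [Mo] and Ghys [Gh2]. Bowden [Bo] found further components of $\mathcal R$. Mann [M1], using the methods of Calegari–Walker [CW], showed that each geometric semi-conjugacy class is a component of $\mathrm{Hom}(\Gamma,\mathrm{Homeo}_+(S^1))$.

These results bound the number of components from below. Mann [M2, Question 2.14] asks whether the number is finite, in any regularity. The strongest converse we know of is due to Mann–Wolff [MW]: a non-geometric action with $e\ne0$ has *some* nontrivial deformation through actions by *homeomorphisms*.

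### 1.2. Bending and smoothness

Mann and Wolff deform actions by bending along a simple closed curve, which uses the centralizer of that curve. In $\mathrm{Diff}^\infty_+(S^1)$ this centralizer is typically cyclic. So it is not evident that a given action has any nontrivial smooth deformation at all, and most of this paper is spent constructing such deformations.

### 1.3. Statement of results

In §3 we deform an action to a Möbius action whenever some nonseparating simple closed curve has Diophantine rotation number. It then suffices to make the rotation number of one such curve vary. In §4 we construct small deformations, and in §5 we use them to create a *handle* in the suspension foliation. In §6 we show that a handle makes large bendings available smoothly. In §7 we find a bending which changes a rotation number.

The proof also gives the following, for every Euler number.

**Theorem 1.1.** *Let $\rho$ be a minimal expanding $C^\infty$ action in which no nontrivial element of $\Gamma$ is infinitely tangent to the identity at a point. Then $\rho$ is geometric or is joined to a Möbius action in $\mathcal R$.*

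We do not answer Mann's question in full. Our paths are smooth rather than analytic, and we do not treat all analytic actions with $e=0$ or all $C^\infty$ actions.

## 2. Background

### 2.1. Suspensions and handles

A *curve* is a nonseparating simple closed curve in $\Sigma$, or an element of $\Gamma$ representing one. We often write $\gamma$ for $\rho(\gamma)$. The translation number of a lift to $\mathbb R$ is denoted $\tau$, and lifts are chosen continuously along paths.

An action is *topologically free* if no nontrivial element of $\Gamma$ is the identity on an interval. It is *expanding* if for every $x$ some $\gamma$ has $\gamma'(x)>1$. Being minimal and expanding is a $C^1$-open condition: finitely many elements suffice to expand every interval to a definite length, and finitely many more move any point into the result.

Fix a hyperbolic metric on $\Sigma$, and let $M\to\Sigma$ be the foliated circle bundle suspending $\rho$. If $\rho$ is minimal, compactness gives

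(2.1) every point of $M$ is within bounded leafwise distance of any given open set.

A loop in a leaf is *hyperbolic* if its linear holonomy is nontrivial. The leaves without holonomy form a residual set. A *generic* leaf is one of these, distinct from any leaves already specified.

A *handle* is a one-holed torus with trivial holonomy in a leaf. A compact subsurface $S$ with trivial holonomy lies in a *box* $S\times I$ of parallel copies. We may change the foliation in the box using any path of homomorphisms $\pi_1S\to\mathrm{Diff}_c(I)$ which are trivial on $\partial S$. Similarly, we may cut along a transverse annulus of parallel loops and reglue by an element of $\mathrm{Diff}_c(I)$.

If $I$ is short, these deformations are $C^0$-small. Suppose $\gamma$ has a finite nonempty periodic set. Then a sufficiently thin modification about a generic leaf changes neither this set nor the germs of $\gamma$ along it.

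### 2.2. Known results

**(HY)** [He, Yo] Let $\alpha$ be Diophantine. Every smooth lift $f$ with $\tau(f)=\alpha$ equals $H^{-1}R_\alpha H$, where $R_\alpha(x)=x+\alpha$. The diffeomorphism $H$ is smooth, is unique up to translation, and depends continuously on $f$. Such lifts form a smooth hypersurface, to which $f\circ(\mathrm{id}+\epsilon X)$ is tangent exactly when $\int X H'^2\,dx=0$.

**(An)** A finitely generated analytic group with an exceptional minimal set is virtually free [Gh1]. Hence an analytic action with nonzero rational Euler class is minimal. A faithful minimal analytic action of $\Gamma$ is expanding. If it is locally discrete, it is analytically conjugate to a lattice in a finite cover of $\mathrm{PSL}(2,\mathbb R)$. See [FK], [De] and [A+, Theorem B and §2.2].

**(Co)** Let $U,J$ be open intervals, and let $D_t$ be a smooth family of diffeomorphisms of $J$, compactly supported in $U\times J$. Then $D_t$ is a product of two commutators of such families. Perfectness is proved in [Ry, Ts], and the bound two follows from [BIP, Theorem 2.2].

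## 3. Curves with Diophantine rotation number

**Proposition 3.1.** *If some curve has Diophantine rotation number under $\rho$, then $\rho$ is joined to a Möbius action.*

*Proof.* Choose standard generators $a,b$ and $\theta=(a_2,\dots,b_g)$, with $a$ the given curve, and lift them to $\mathbb R$. We may assume $a=R_\alpha$. The relation reads
$$aba^{-1}=\kappa b,\qquad\text{or equivalently}\qquad bab^{-1}=\kappa^{-1}a .$$
Here $\kappa=\kappa_\theta$ is a product of $g-1$ commutators minus an integer $e$, which is the Euler number up to sign. Since $\tau(\kappa^{-1}a)=\alpha$, the map $\kappa$ has a fixed point. We may assume that $\rho$ does not act by rotations.

*Step 1. We may assume that the fixed points of $\kappa$ are hyperbolic.*

By (HY), paths in $\mathcal S=\{\theta:\tau(\kappa_\theta^{-1}R_\alpha)=\alpha\}$ lift to $\mathcal R$. The variations of $\kappa^{\pm1}$ are spanned by the vector fields $Y-t^*Y$ with $t\in\langle\theta\rangle$. So $\mathcal S$ is a regular hypersurface unless $\theta$ preserves the form $H'dx$ given by (HY). That would force $\kappa=\mathrm{id}$ and $H'=1$, and $\rho$ would act by rotations.

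The derivative of $\theta\mapsto\kappa_\theta$ has infinite rank, so we can move in $\mathcal S$ to make $\kappa\neq\mathrm{id}$. Then $\kappa$ preserves no smooth volume form, so conjugating $\theta$ is transverse to $\mathcal S$. Hence a short path starting at $\theta$ can be conjugated continuously into $\mathcal S$.

It remains to see that hyperbolicity is dense among all tuples $\theta$. First perturb $\theta$ to have no common fixed point. Then $\theta\mapsto\kappa_\theta(x)$ is a submersion for each $x$, and Sard's theorem applies.

*Step 2. The open set $\mathcal U$ of tuples for which $\kappa-\mathrm{id}$ takes both signs is path connected, up to the choice of lifts.*

After a perturbation, $\kappa$ has a fixed point with derivative greater than $1$. Follow this point through each commutator $fhf^{-1}h^{-1}$, where it takes the values $x_0,\dots,x_4$. Put
$$u=x_2-x_1,\quad u'=x_3-x_0,\quad v=x_3-x_2,\quad v'=x_4-x_1 .$$
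These numbers and the starting point determine the trajectory. It closes up exactly when
$$\textstyle\sum(u'-u+v'-v)=e.\tag{3.1}$$
Maps $h,f$ with this trajectory exist exactly when each pair $(u,u')$ and $(v,v')$ consists of equal integers or lies in one component of $\mathbb R\setminus\mathbb Z$.

Not all pairs are integral, since the derivative is not $1$. So we can perturb all of them off $\mathbb Z$, restoring (3.1) with a non-integral pair. After changing lifts, all the numbers lie in $(0,1)$.

These trajectories form a convex set. So do the allowed logarithmic derivatives along a trajectory, and so do the tuples with given $1$-jets there. This proves the claim, and (3.1) shows that $|e|\le2g-3$.

*Step 3. A space of limits.*

Let $\mathcal Z$ consist of the pairs $(\theta,\beta)$ such that $\beta\ge\mathrm{id}$ and $\kappa\beta\ge\mathrm{id}$, and these two maps have nonempty, disjoint fixed sets. For such a pair, $\theta\in\mathcal U$.

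Conversely, given $\theta\in\mathcal U$, let $\beta_\theta$ be the regularized maximum of $\mathrm{id}$ and $\kappa^{-1}$. It exceeds the maximum near $\mathrm{Fix}\,\kappa$ and equals it elsewhere. With a fine enough regularization, any $(\theta,\beta)\in\mathcal Z$ is joined linearly in $\mathcal Z$ to $(\theta,\beta_\theta)$. So $\mathcal Z$ is path connected.

Replacing $b$ by $bR_t$ preserves the relation. Let $\beta=bR_t$ for the largest $t$ with $\tau(bR_t)=0$. Since $\kappa\beta$ is conjugate to $\beta$, both maps are at least $\mathrm{id}$ and have fixed points. A common fixed point would be a non-hyperbolic fixed point of $\kappa$. So $\rho$ determines a point of $\mathcal Z$.

*Step 4. Any two actions which determine points of $\mathcal Z$ in this way are joined in $\mathcal R$.*

Along a path in $\mathcal Z$, choose continuously a smooth partition of unity $\psi_1+\psi_2=1$, with $\psi_1=1$ near $\mathrm{Fix}\,\beta$ and $\psi_2=1$ near $\mathrm{Fix}\,\kappa\beta$. For $\eta$ small and $\mu\in[0,\eta]^2$, put
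$$\beta_\mu=\beta\circ(\mathrm{id}+\mu_1\psi_1+\mu_2\psi_2).$$
For small Diophantine $\epsilon>0$, the equation $\tau(\beta_\mu)=\epsilon$ defines $\mu_1$ as a function of $\mu_2$. This function tends uniformly to $0$ with $\epsilon$. By (HY), its slope is $-\int\psi_2\,d\nu/\int\psi_1\,d\nu$, where $\nu$ is the probability measure proportional to $H'^2dx$.

For $C=\operatorname{supp}\psi_2$ we have
$$1\ge\nu(\beta_\mu^nC)=\int_C\frac{d\nu}{(\beta_\mu^n)'}.$$
When $\mu_1=0$, the set $C$ misses the fixed points, so $(\beta_\mu^n)'\to0$ uniformly on $C$ by bounded distortion. Hence $\nu(C)$ and the slope tend to $0$ with $\epsilon$, uniformly along the path.

The same argument applies to $\kappa\beta_\mu$, with the indices exchanged. Thus, for fixed small $\epsilon$, the system $\tau(\beta_\mu)=\tau(\kappa\beta_\mu)=\epsilon$ has a unique solution, which varies continuously. Set $b=\beta_\mu$ and solve for $a$ using (HY). At the two ends of the path, uniqueness gives $b=\beta R_t$. There $a$ is determined up to the centralizer of $b$, which is connected.

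*Step 5. A Möbius model.*

Since $|e|\le 2g-3$, there is a Möbius tuple $\theta$ for which $\kappa_\theta$ is hyperbolic and has fixed points on $\mathbb R$ [EHN, Go]. Such a $\kappa$ is a product of opposite rotations, with rotation numbers $\pm\alpha$, about two points of $\mathbb H^2$. So $\kappa=aba^{-1}b^{-1}$ with $a$ elliptic of rotation number $\alpha$. Step 4 joins $\rho$ to this Möbius action. ∎

## 4. Perturbing holonomy

### 4.1. Statement of the Perturbation Theorem

Let $K$ be a finite piecewise geodesic graph embedded in a finite union of leaves. Call $K$ *admissible* if every component of its complement in a leaf is unbounded. A holonomy map is *$K$-free* if it is given by a path in $\Sigma$ whose lifts from the domain all miss $K$.

A *$K$-free pair* $(f,V)$ consists of:

- a $K$-free map $f$ with a hyperbolic fixed point $p$; and
- a vector field $V$ with $V(p)\ne0$, whose flow maps $V^t$, for small $|t|$, are $C^\infty$ limits of $K$-free maps on a fixed neighborhood of $p$.

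**Theorem 4.1 (Perturbation).** *Suppose that $\rho$ is minimal, $K$ is admissible, and there is a $K$-free pair. Let $h_1,\dots,h_n$ be the holonomy maps, on short fixed intervals, of the loops of $K$ determined by a spanning forest. Then every $C^\infty$-small perturbation of the $h_i$ is the holonomy, along the same paths in $\Sigma$, of a minimal action. This action depends continuously on the perturbation and equals $\rho$ for the trivial perturbation.*

### 4.2. Proof of the Perturbation Theorem

#### 4.2.1. Linearization

Triangulate $\Sigma$ so that $K$ lies over the $1$-skeleton. Let $\theta$ assign a circle diffeomorphism to each edge, and let $D(\theta)$ list the holonomies around the faces. The solutions of $D(\theta)=\mathrm{id}$ give actions. Let $\theta_0$ give $\rho$.

Varying one edge by a vector field $X$ varies the two adjacent faces by $u^*X$ and $-v^*X$, where $u,v$ are words in $\theta$. Sum this along a path from a face $F$ to a face $F'$. We get a variation whose image under $dD_\theta$ is $Y$ at $F$ and $-w_*Y$ at $F'$. Here $w$ is a word which equals the holonomy of the path when $\theta=\theta_0$. We call this operation *transporting* $Y$.

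If the holonomy is $K$-free on $\operatorname{supp}Y$, then the variation vanishes near $K$ for all $\theta$ near $\theta_0$.

#### 4.2.2. A subdivision operator

The following is a linear form of Mather's rolling-up construction [Mt]. Choose a coordinate in which $f^{\pm1}(x)=\lambda x$ on $[-10,10]$, with $\lambda<1$. Conjugating $V^{\lambda^nt}$ by powers of $f$ shows that translations are limits of $K$-free maps.

Let $\epsilon$ be a high power of $\lambda$. For $|j|\le2/\epsilon+1$, choose $K$-free maps $\gamma_j$ which are very $C^4$-close to $x\mapsto x/\epsilon-j$ on $[(j-2)\epsilon,(j+2)\epsilon]$. Regard them as words in $\theta$. Choose $\chi$ supported in $(-1,1)$ with $\sum_j\chi(y-j)=1$. On vector fields supported in $[-2,2]$, define
$$\mathcal LX=\sum_j(\gamma_j)_*\big(\chi(x/\epsilon-j)X\big),\qquad \Pi X=\epsilon^{-2}\Big(\int X\Big)\chi .$$
Then $X-\mathcal LX$ is the image under $dD_\theta$ of a sum of $K$-free transports.

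If the $\gamma_j$ were exactly affine, we would have
$$\mathcal LX(y)=\chi(y)\,\epsilon^{-1}\sum_jX(\epsilon(y+j)).$$
The factor after $\chi$ is $1$-periodic, has mean $\epsilon^{-2}\int X$, and has third derivative at most $5\epsilon\|X\|_3$. So
$$\|(\mathcal L-\Pi)X\|_3\le C\epsilon\|X\|_3,$$
with $C$ independent of $\epsilon$. This persists for our $\gamma_j$ and for $\theta$ near $\theta_0$. Indeed, the terms involving $X'''$ still have total coefficient $O(\epsilon)$, and the remaining terms change by $o(1)\|X\|_3$.

The operator $(1-\Pi)^{-1}=1+(1-\epsilon^{-2})^{-1}\Pi$ is bounded independently of $\epsilon$. So for small $\epsilon$, the operator $B=(1-\Pi)^{-1}(\mathcal L-\Pi)$ has $C^3$ norm at most $1/2$.

For $r\geq3$, the terms of $(\mathcal LX)^{(r)}$ involving $X^{(r)}$ have total coefficient at most $(5/\epsilon)(2\epsilon)^{r-1}\le1/4$. Interpolating the other terms gives
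$$\|BX\|_r\le\tfrac12\|X\|_r+C_r(1+\|\theta\|_{r+1})\|X\|_3 .$$
Thus $(1-\mathcal L)^{-1}=\sum_n B^n(1-\Pi)^{-1}$ converges in every $C^r$, with tame bounds. It is therefore a smooth tame family [Ha, II.3.1.1].

#### 4.2.3. The nonlinear equation

By admissibility and (2.1), each point of $M\setminus K$ is joined to the interval $(-1,1)$ by a leafwise path missing $K$. A finite partition of unity therefore transports any collection of vector fields on the faces into $(-1,1)$. Applying $(1-\mathcal L)^{-1}$, we get a smooth tame right inverse of $dD_\theta$ whose values vanish on a fixed neighborhood of $K$.

Let $\zeta$ be a cutoff which vanishes near $K$ and equals $1$ outside that neighborhood. The derivative of
$$(\theta,X)\mapsto\big(\theta,\,D(\theta\circ(\mathrm{id}+\zeta X))\big)$$
then has a smooth tame right inverse. By the Nash–Moser theorem [Ha, III.1.1.3], the map has a smooth local right inverse through $(\theta_0,0)$.

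Hence every $\theta$ near $\theta_0$ can be corrected to a solution without changing it near $K$. Apply this after perturbing one segment in each edge of $K$ outside the forest.

Finally, the $\gamma_j$ show that $\rho$ is expanding, so nearby actions are minimal. ∎

## 5. Creating a handle

Our first lemma combines ideas of Deroin [De] with Nakai's construction of flows [Na]. Its last assertion is in the spirit of [ER].

**Lemma 5.1.** *Let $\rho$ be minimal, expanding, topologically free and not geometric. Let $K$ be a possibly empty disjoint union of simple hyperbolic loops. Then there is a $K$-free pair.*

*Moreover, suppose that $h$ is a homeomorphism near the identity and $h\rho h^{-1}$ is a smooth action $C^1$-close to $\rho$. Then $h$ is smooth.*

*Proof.* Near every point there is a $K$-free map with derivative greater than $2$. Off the leaves of $K$, this holds because $\rho$ is expanding. On those leaves, we wind along a loop parallel to a component of $K$.

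So there are $\delta>0$ and a finite family of such maps, such that the $\delta$-neighborhood of each point lies in one of their domains. An *itinerary* of $x$ is a sequence $\pi_n=\gamma_n\cdots\gamma_1$ of products from this family, in which $\gamma_{n+1}$ is defined on the $\delta$-neighborhood of $x_n=\pi_nx$.

On that neighborhood $\pi_n^{-1}$ is $K$-free. By bounded distortion, the charts
$$\psi_n=\pi_n'(x)\,(\pi_n^{-1}-x)$$
form a precompact family of $C^\infty$ embeddings. Since derivatives grow exponentially, $n\mapsto\pi_n^{-1}$ is a uniform quasigeodesic in $\Gamma$. It has an endpoint in $\partial\Gamma$.

*Case 1.* Suppose that, whenever $\gamma$ is $K$-free near $x$, it carries the endpoint of every itinerary of $x$ to the endpoint of every itinerary of $\gamma x$.

The endpoints then define a map $\xi:S^1\to\partial\Gamma$. It is continuous, because nearby points share long initial itineraries. It is equivariant off the leaves of $K$, and hence everywhere.

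If $\xi(x)=\xi(y)$, the two itineraries fellow travel. So $\pi_n$ maps a shrinking interval about $y$ onto an interval of definite length. It follows that the fibers of $\xi$ are finite.

Hence $\xi$ is injective on some interval. Otherwise every interval would contain two disjoint intervals with the same image, and nesting these would give an infinite fiber. By minimality, $\xi$ is a covering map. Then $\rho$ is geometric, contrary to hypothesis.

*Case 2.* Otherwise, take $\gamma$ and itineraries $\pi$ of $x$ and $\varpi$ of $\gamma x$ which violate the condition.

Choose $m=m(n)$ so that $(\varpi_m\gamma)'(x)$ is comparable to $\pi_n'(x)$. The elements $\varpi_m\gamma\pi_n^{-1}$ tend to infinity in $\Gamma$. On intervals of definite length they are $K$-free and precompact. Quotients of consecutive terms of a subsequence give nontrivial $K$-free elements $u_n\to\mathrm{id}$ in $C^\infty$ on an interval.

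Choose $y$ in this interval which is moved by every $u_n$. From now on, let $\pi$ denote an itinerary of $y$. Given small $d>0$, choose $m=m(n)$ so that $\pi_m'(y)|u_ny-y|$ is comparable to $d$. A subsequence of $\pi_mu_n\pi_m^{-1}$ converges to a map which, in a limit of the charts $\psi_m$, is a translation of size comparable to $d$.

Letting $d\to0$ and taking powers, we obtain all small translations in a limit chart centered at an accumulation point $z$ of $(y_m)$. If $m\ll m'$ and $y_m,y_{m'}$ are near $z$, then $\pi_m\pi_{m'}^{-1}$ has a hyperbolic fixed point near $z$. This gives the pair.

For the last assertion, take $K=\emptyset$ and use the same group elements for $h\rho h^{-1}$. The finite family is still expanding, so the corresponding charts are precompact. In these charts the elements $\varpi_m\gamma\pi_n^{-1}$ are asymptotically linear. Their slopes are bounded above and below, because they converge uniformly to a homeomorphism.

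The construction therefore produces translations for both actions at once. So $h$ is affine in the limit charts, and by minimality it is smooth everywhere. ∎

**Lemma 5.2.** *Let $\rho$ be minimal, and let $c$ be an essential simple loop in a leaf without holonomy. Regluing along an arbitrarily thin annulus $c\times I$ produces an action with a handle.*

*Proof.* If $c$ is nonseparating or bounds a compact surface, the leaf already contains a handle. Otherwise both sides of $c$ are unbounded. By (2.1), each side contains an arc from $c$ to its first return to the annulus, at a nonzero height.

If one arc returns on the opposite side of the annulus, reglue so that it closes up. If each arc returns on its own side, reglue so that the two endpoints of one match the two endpoints of the other.

In either case, choose the germs of the regluing so that the new loop has trivial holonomy. This loop crosses some circle $c\times\{s\}$ exactly once, so the two span a handle. ∎

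**Proposition 5.3.** *Let $\rho$ be minimal, expanding, topologically free and not geometric. Then $\rho$ is joined to a minimal action with a handle. The path is an arbitrarily small deformation, followed by a thin regluing about a generic leaf.*

*Proof. Step 1. Two hyperbolic loops.*

By Lemma 5.1 with $K=\emptyset$, we have the maps $\gamma_j$ of §4.2.2. Positive words in $\gamma_0^{-1}$ and $\gamma_3^{-1}$ have infinitely many hyperbolic fixed points. The corresponding closed paths are uniform quasigeodesics, so they stay within bounded distance of the convex cores of their leaves. Hence either two leaves contain hyperbolic loops, or one such leaf has infinite type.

In the first case, take a simple hyperbolic loop in each leaf. In the second case, take a simple hyperbolic loop $K_1$ and a disjoint simple loop $K_2$ which is independent of it in the homology of the leaf. If $K_2$ is not hyperbolic, replace it by its band sum with a copy of $K_1$.

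In both cases $K_1\cup K_2$ is admissible. Lemma 5.1 and Theorem 4.1 give minimal actions $\rho_s$, with $\rho_{s_0}=\rho$, parametrized by the logarithmic multipliers $s\in\mathbb R^2$ of the two loops.

*Step 2. For some $s$ of irrational slope arbitrarily near $s_0$, the two loops lie in one leaf.*

Suppose not. Take continuously varying points $p_1,p_2\in\mathbb R$ representing the two leaves. The relative order of their lifted orbits is then constant on radial segments of irrational slope. Passing to the limit, strict inequalities between the two orbits at $s_0$ give weak inequalities at $ts_0$, for $t$ near $1$.

Both actions are minimal, so this defines a conjugacy from $\rho$ to $\rho_{ts_0}$, which tends to the identity as $t\to1$. By Lemma 5.1 it is smooth. This is impossible, because the multipliers differ.

*Step 3. A nontrivial element which is the identity on an interval.*

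Pass to the action given by Step 2. Enlarge $K_1\cup K_2$ to a compact connected subsurface $F$ with no bounded complementary component. Its spine $K$, a wedge of circles, is admissible. Among the holonomy generators and their inverses are a contraction $f$ and a germ $h$ whose logarithmic multipliers have irrational ratio.

Linearize $f$ at the fixed point $0$. The maps $f^{-n}(f^ih^j)f^n$ show that the flow of $V=x\partial_x$ is a limit of $K$-free maps on a short interval $(0,\delta)$. The same then holds for $W=h^*V$.

If $W/V$ is constant just to the right of $0$, then $h$ is linear there, and $[f,h]$ is the required element. Otherwise some field $W-cV$ has a simple zero in $(0,\delta)$. By Trotter's formula its flow is a limit of $K$-free maps, so some $K$-free map has a hyperbolic fixed point there. Thus there is a $K$-free pair, and Theorem 4.1 lets us perturb $f$ and $h$ freely in some $C^r$-neighborhood.

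First arrange, keeping the ratio irrational, that some power $\ell$ of $f$ is $x\mapsto x/N$ in its linearizing coordinate, with $N\ge8$ an integer. Define
$$c_1=\ell^{-1}h^{-1}\ell h,\qquad c_{j+1}=(\ell^{-1}c_j\ell)^{-N^j}c_j .$$
By induction, $c_m(x)=x+O(x^{m+1})$. Moreover $c_m=wh$, where $w$ is a word in the elements $\ell^{-i}h\ell^i$ with $i\ge1$. In particular, $c_m\neq1$ in $\Gamma$.

Take $m\geq r$ and $\eta$ small. Replace $h$ by $w^{-1}$ on $[\eta,2\eta]$, interpolating inside $[\eta/2,3\eta]$. This changes $h$ by $O(\eta^{m+1-r})$ in $C^r$. In evaluating $c_m$ on $[\eta,2\eta]$, the word $w$ uses $h$ only below $\eta/2$. So $c_m$ is now the identity on $[\eta,2\eta]$.

*Step 4. The handle.*

A generic leaf through the interval of Step 3 contains an essential simple loop. Apply Lemma 5.2 with an annulus which misses a neighborhood of $F$.

For small $\delta$, every leaf meeting $(0,\delta)$ is still dense in it, because of the flow of $V$. If the annulus is thin enough, every leaf still meets $(0,\delta)$. So the new action is minimal. ∎

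## 6. Smooth bending

### 6.1. Statement of the Bending Theorem

Call a diffeomorphism *Morse–Smale* if it has periodic points and all of them are hyperbolic. Let $a$ be a Morse–Smale curve with period $q$ and periodic set $P$. Write $\Gamma$ as an HNN extension of $A=\pi_1(\Sigma\setminus a)$, with stable letter $b$.

Let $Z$ be the group of homeomorphisms which commute with $a$, fix $P$ pointwise, and are diffeomorphisms off $P$. We order $Z$ using the lifts with fixed points. The *bending* $\rho^\phi$, for $\phi\in Z$, agrees with $\rho$ on $A$ and sends $b$ to $b\phi$. It is usually not smooth.

**Theorem 6.1 (Bending).** *Suppose that $\rho$ is minimal, has a handle, and that $A$ has no finite orbit. For every $\omega\in Z$ there is a path $\phi_t$ in $Z$ from the identity to some $\phi_1\ge\omega$, such that $\rho^{\phi_t}$ is a uniform $C^0$ limit of paths in $\mathcal R$ starting at $\rho$. The same holds with $\phi_1\le\omega$.*

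Let $T\subset M$ be the torus over $a$. It has finitely many closed leaves. We call its other leaves *lines*. In each annulus between closed leaves, the lines are parametrized by a circle. Bending reglues $M$ along $T$ by lifted diffeomorphisms of these circles. A *piece* is a leaf of $M$ cut along $T$.

### 6.2. Proof of the Bending Theorem

#### 6.2.1. Absorbing the error

We use the familiar device of absorbing holonomy in the genus of a leaf (compare [Ga]).

**Lemma 6.2.** *Let $\phi_t$ be a smooth path in $Z$ which is the identity near $t=0$. Suppose that for each $t_0$ and each closed leaf $\ell$ of $T$, some leaf of $\rho^{\phi_{t_0}}$ contains a one-holed genus two surface $S$ with trivial holonomy, such that:*

1. *$S$ meets the closed leaves of $T$ only in one boundary point, which lies on $\ell$;*
2. *near each line meeting $S$, the map $\phi_t$ is independent of $t$ for $t$ near $t_0$.*

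*Then $\rho^{\phi_t}$ is a uniform $C^0$ limit of paths in $\mathcal R$ starting at $\rho$.*

*Proof.* Cover $[0,1]$ by finitely many open intervals on each of which such surfaces can be fixed. The group $Z$ is convex in coordinates where $a^q$ is a translation. A partition of unity in time therefore writes $\phi_t$ as a finite product of factors. Each factor is supported on one annulus of $T$ and in a compact part of one time interval.

Truncate each factor at both ends of its annulus, as follows. Near a periodic point, let $u$ be minus the logarithm of the absolute value of a linearizing coordinate for $a^q$. The displacement of the factor is periodic in $u$. Multiply it by a slowly varying cutoff located near $u=n$. Then transport the result to the rest of the periodic orbit by $a,\dots,a^{q-1}$.

Use large and widely separated depths $n=n_\nu$ for the different truncations $\nu$. The product $\hat\phi_t$ of the truncated factors is smooth. Its commutator with $a$ is a product of families $D_{\nu,t}$, supported in disjoint intervals $J_\nu$ at distance comparable to $\exp(-n_\nu)$ from $P$. Each family is trivial outside a compact part of its time interval.

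Reglue by $\hat\phi_t$ along $a$, except over a small disk $\Delta$. This gives a smooth foliation outside the boxes $\Delta\times J_\nu$, with holonomy $D_{\nu,t}$ around each box.

Slide the boundary point of the corresponding surface $S_\nu$ along $\ell$ to this box, and enlarge the box to $(\Delta\cup S_\nu)\times J_\nu$. For large depths these boxes are embedded. Those present at the same time are disjoint, because they lie at incomparable transverse distances from the compact leafwise set $\bigcup S_\nu$.

By (Co), $D_{\nu,t}$ is a product of two commutators. Use the four factors as the holonomy of the two handles of $S_\nu$. This fills each box with a smooth foliation, depending smoothly on $t$, which is the original product near both ends of the time interval and near $t=0$.

As the depths tend to infinity, $\hat\phi_t\to\phi_t$ and the boxes become arbitrarily thin. So the holonomy converges uniformly to $\rho^{\phi_t}$. ∎

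#### 6.2.2. A graph of pieces

A large bending destroys any particular handle which crosses $T$. We shall use an Euler characteristic count to see that new ones always appear. Form the graph whose vertices are the pieces and whose edges are the lines.

By minimality, a generic leaf has genus at least two. If its graph were a tree of planar pieces, the leaf would be planar. So it contains either a loop following an embedded cycle of the graph, or a handle inside a piece. Let $H$ be a compact connected subsurface containing this loop or handle, and also a one-holed genus two surface. Fix a thin box around $H$.

Let $E$ be the piece on the left of a closed leaf $\ell$ of $T$. Since $A$ has no finite orbit, the closure of $E$ contains a perfect minimal set of $A$. Join a point $y$ of this set to a copy of $H$ by a leafwise arc. After moving $y$ slightly within the minimal set, the arc misses the closed leaves of $T$.

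Take parallel copies of this configuration through distinct points of $E$ converging to $y$. After passing to a subsequence, no line meets two of these copies.

For each $\ell$, one copy supplies a surface $S_\ell$ as in Lemma 6.2 for $\phi=\mathrm{id}$. Choose ten more copies for each $\ell$, avoiding the lines which meet any of these surfaces. Each copy supplies a path in the graph from $E$ to a cycle or to a handle inside a piece. Record each such handle as an extra loop edge.

The union is a finite graph $R$. All its vertices have degree at least $2$, and each of the vertices $E$ has degree at least $10$.

In each piece $v$ of $R$, choose a compact connected surface $F_v$ consisting of a disk and the recorded handles. Choose it to touch each incident line of $R$ in one arc. When $v=E$, let it also reach the relevant closed leaves. Its holonomy is trivial.

Thicken the $F_v$ to disjoint boxes. The height in these boxes gives a coordinate $\alpha_i(s)$ on the lines near the $i$-th edge of $R$ from the left, and a coordinate $\beta_i(s)$ from the right.

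#### 6.2.3. Moving two edges at a time

Choose small numbers $\epsilon_{ij}$ which are linearly independent over $\mathbb Q$. Say that $\phi$ *matches* the left end $i$ to the right end $j$ if it glues $\alpha_i(s)$ to $\beta_j(s+\epsilon_{ij})$ for all $s$ in a fixed short interval about $0$.

First deform $\phi$ near the lines of $R$ so that each $i$ is matched to $i$. The surfaces $S_\ell$ persist during this stage.

Now work in one annulus, where the ends are cyclically ordered. Release one left end and move it into the next gap. Advance the other left ends, one at a time, each into the place just vacated. Finally, match the released end to the remaining place. Pause between successive moves.

This shifts the matching cyclically by one step. Repeating it in each annulus, in either direction, makes $\phi_1\ge\omega$ or $\phi_1\le\omega$. Annuli containing no edge of $R$ can be moved freely.

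Near any time after the first stage, all but at most four half-edges are matched by a gluing independent of $t$. Let $C$ be the component containing $E$ of the graph formed by these matched edges and the handle loops. Then
$$\chi(C)=\sum_{v\in C}\big(1-\tfrac12\deg_Cv\big)\le(1-5)+2=-2,$$
so $C$ has rank at least $3$.

Join the $F_v$ along $C$ by bands running along the lines. Let $\hat F$ be the cover of the resulting surface whose deck group is the first homology of $C$ with the handle loops removed. This cover has genus at least two:

- If $C$ has at least two handle loops, this is immediate.
- If $C$ has exactly one, that handle has infinitely many lifts.
- If $C$ has none, a spine of $\hat F$ contracts onto the nonplanar Cayley graph of $\mathbb Z^r$, with $r\ge3$. So $\hat F$ has positive genus, and hence infinite genus.

Distinct sheets of $\hat F$ over $F_v$ correspond to distinct heights in its box, by the independence of the $\epsilon_{ij}$. So any given compact part of $\hat F$ embeds in the leaf through $F_E$, with trivial holonomy, once the $\epsilon_{ij}$ are small. There are only finitely many matchings, so one choice works for all of them.

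This supplies the surfaces required by Lemma 6.2 at every time. ∎

## 7. Making a rotation number vary

The use of alternating periodic sets in this section follows Mann–Wolff [MW]. The computation of translation numbers by monotone maps of finite sets follows Calegari–Walker [CW].

**Proposition 7.1.** *Suppose that $\rho$ is minimal and has a handle. Suppose also that some curve has a nonempty periodic set, all of whose points have finite multiplicity. Then the translation number of some curve is nonconstant along some path in $\mathcal R$ starting at $\rho$.*

We assume throughout this section that the conclusion fails. Let $\mathcal H$ be the set of minimal actions with a handle in the path component of $\rho$.

### 7.1. General position

Theorem 4.1 can be used within $\mathcal H$ for any admissible $K$. To see this, take a handle and a one-holed genus two surface $S$ in two generic leaves. In a thin box about $S$, deform the holonomy to $(f,\mathrm{id},V^1,V^{\sqrt2})$, where $f$ has a hyperbolic fixed point at which $V\ne0$.

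Each new leaf contains an old leaf minus the box, since $\partial S$ is connected. So minimality and admissibility persist. Add a spine of the spare handle to $K$, and leave its holonomy unperturbed. The box supplies a $K$-free pair. By §2.1, this preparation does not affect any finite periodic sets under consideration.

Apply this with $K$ the closed lift of the given curve through a degenerate periodic point. This loop is admissible, since its projection is homologically nontrivial. Making the point hyperbolic decreases $\sum(\text{multiplicity}-1)$ over the periodic points. After finitely many steps, the curve is Morse–Smale.

**Lemma 7.2.** *Let $u,v\in\Gamma$ be noncommuting elements which are Morse–Smale for an action in $\mathcal H$. We can deform within $\mathcal H$ so that their periodic sets are disjoint. The periodic points of any finite list of Morse–Smale elements persist and move arbitrarily little.*

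*Proof.* We remove one common periodic point $0$ at a time. Replace $u,v$ by powers fixing $0$. Enclose their loops in a compact subsurface with admissible spine. Then $u,v$ are noncommuting words in the holonomy generators $h_i$.

Approximate $h_i$ by a polynomial $p_i$ with the same $1$-jet at $0$. Consider the germs
$$m_i\circ\big((1-z)x+z\,p_i(x)/p_i'(0)\big),\qquad z\in\mathbb C,\quad m_i\in\mathrm{PSL}(2,\mathbb C).$$
Along the segment $0\le z\le1$, $m_i(x)=p_i'(0)x$, the word $u$ has a simple fixed point at $0$. Its continuation $p$, and therefore $v(p)-p$, is holomorphic near this segment.

The function $v(p)-p$ does not vanish identically at $z=0$, because generic Möbius tuples generate free groups. So it is nonzero at real parameters arbitrarily near the endpoint $z=1$. Theorem 4.1 realizes these parameters. ∎

### 7.2. Dehn twists

Write $P^+(y)$ and $P^-(y)$ for the attracting and repelling periodic points of $y$.

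**Lemma 7.3.** *Let $y_j$ be Morse–Smale and let $w_j$ be diffeomorphisms, for $j\in\mathbb Z/m$. Suppose $w_jP^+(y_{j+1})\cap P^-(y_j)=\emptyset$. Let $\sigma_j:P^+(y_{j+1})\to P^+(y_j)$ send $p$ to the attractor whose basin contains $w_jp$. For large $N$ divisible by all the periods,*
$$c_N=y_1^Nw_1\cdots y_m^Nw_m$$
*is Morse–Smale. It has as many attracting periodic points as $\sigma_1\cdots\sigma_m$ has periodic points.*

*If each $y_j^N$ is lifted with fixed points, then $\tau(c_N)$ is the translation number of the lifted composite. This last assertion also holds when the $w_j$ are homeomorphisms.*

*Proof.* Take small neighborhoods $U_j^\pm$ of $P^\pm(y_j)$. The map $y_j^N$ strongly contracts the complement of $U_j^-$ into $U_j^+$. Its inverse strongly contracts the complement of $U_j^+$ into $U_j^-$.

An orbit which avoids $U_j^-$ at one step does so at all later steps, and follows the maps $\sigma_j$. Each cycle of these maps gives one attracting orbit. Any other periodic orbit lies in $U_j^-$ at every step, so it is expanded at every step. The assertion about $\tau$ uses only the inclusions. ∎

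Twisting a curve $\pm N$ times about disjoint curves which it crosses gives a word of this form, with one factor for each crossing.

Let $k$ be the least number of attracting periodic points of a Morse–Smale curve, over all actions in $\mathcal H$. Take an action and a curve $a$ attaining it.

Choose a pants decomposition whose dual graph is the theta graph if $g=2$, and is simple and $3$-connected if $g\ge3$. We may assume that all its curves cross $a$. Apply Lemma 7.2 to the successive crossings, and then twist many times about $a$. By Lemma 7.3, every pants curve is now Morse–Smale with exactly $k$ attracting periodic points.

Call an essential simple arc in a pair of pants a *seam* if it joins distinct boundary curves, and a *wave* otherwise. By Lemma 7.2, we may assume that lifts of pants curves joined by a seam or wave have disjoint periodic sets. We use two families of curves.

(a) Any two seams on opposite sides of a pants curve $x$ lie consecutively on a curve which is made of seams and always crosses $x$ in the same direction. For $g\ge3$, follow an embedded cycle in the dual graph. For $g=2$, the crossing sequence is $y,x$ or $y,x,z,x$.

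(b) Every wave lies on a curve. Close it up with a wave in the adjacent pair of pants. Of the two ways to match the endpoints, at least one gives a nonseparating curve.

Twist these curves about all the pants curves, with arbitrary signs. By the minimality of $k$, every $\sigma_j$ is a bijection. This gives two conclusions.

(7.1) If lifts $x,y$ are joined by a seam, each of $P^\pm(x)$ alternates with each of $P^\pm(y)$.

(7.2) If lifts $z,z'$ are joined by a wave and oriented as boundary curves, then $P^+(z)$ alternates with $P^+(z')$.

Color the $2k$ components of the complement of the periodic set of $x$ alternately black and white. By (7.1), each of the sets $P^\pm(y)$ has one point in each component of a single color. We call this its *$x$-color*.

### 7.3. Colors

**Lemma 7.4.** *The sets $P^\pm(y)$, for lifts $y$ joined to $x$ by a seam on one side, all have the same $x$-color. Those on the other side all have the opposite color.*

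*Proof.* Take a curve as in (a), and twist it about every pants curve except $x$. Under a bending $\phi$ along $x$, each $w_j$ which crosses $x$ has the form $ub\phi v$, with $u,v\in A$. So $\tau(c_N)$ is monotone in $\phi$.

The corresponding $\sigma_j$ compares $\phi(vP^+(y_{j+1}))$ with $(ub)^{-1}P^-(y_j)$. Before bending, these are periodic sets of lifts on opposite sides of $x$.

Let $\omega\in Z$ equal $x^{q}$ or $x^{-q}$ on each component, whichever moves points forward. If the two sets have different colors, then $\sigma_j$ is independent of $\phi$. If they have the same color, then for large $n$ the lifted maps $\sigma_j$ at $\phi=\omega^{n}$ and $\phi=\omega^{-n}$ are increasing bijections which differ by one step.

In the second case, for large $N$, one of these two bendings changes $\tau(c_N)$. By monotonicity, Theorem 6.1 and the continuity of $\tau$, some path in $\mathcal R$ changes it too. The theorem applies because $A$ contains two elements with disjoint periodic sets, and so has no finite orbit. This contradicts our standing assumption.

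So the colors differ. When the two seams end on different pants curves, all four choices of signs are available. When they end on the same curve, which happens only for $g=2$, at least one choice is available. These comparisons connect all the sets in the statement. ∎

### 7.4. Ping-pong

Fix a lifted pair of pants $\Pi$. Its boundary lines and lifted seams form the vertices and edges of a Farey tessellation, with two orbits of triangles.

For each vertex $x$, let $W_x$ be the union of the $k$ closed components whose color is not used by the neighbors of $x$. If $x,y$ are adjacent, neither of $W_x,W_y$ contains an endpoint of the other. So they are disjoint, and their arcs alternate. Give each triangle a sign, according to the cyclic order of its three families of arcs.

**Claim.** *All triangles of $\Pi$ have the same sign.*

*Proof.* List the neighbors $v_j$ of $x$ counterclockwise. Each component of $S^1\setminus W_x$ contains one point of each $P^+(v_j)$. By (7.2), the order of the points of $P^+(v_j)$ and $P^+(v_{j+2})$ is the same in every component. The generator $x$ shifts the indices by two, so this order is the direction $d(x)$ in which $x^q$ moves these components. In particular, it does not depend on $j$.

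Suppose that adjacent triangles have opposite signs. Take an edge $xy$ with opposite vertices $z,z'$. Then $W_z$ and $W_{z'}$ lie in the same components of the complement of $W_x\cup W_y$. But $z,z'$ occur in opposite orders around $x$ and around $y$. Hence $d(x)=-d(y)$. This cannot hold for all three edges of a triangle. ∎

Thus, across each edge $xy$, the two opposite vertices occupy different components of the complement of $W_x\cup W_y$. By induction on the dual tree, all the sets $W_x$ belonging to $\Pi$ are disjoint.

The handle gives a nonabelian subgroup of $\Gamma$ which fixes an interval pointwise. Choose $p$ in this interval, not periodic for any lift of a pants curve.

By Lemma 7.4, for each such lift $x$, the point $p$ lies in $W_x$ for exactly one of the two adjacent lifted pants. Orient the corresponding edge of the tree of lifted pants away from that one. By disjointness, each vertex has at most one outgoing edge. So the stabilizer of $p$ fixes an end of the tree or its unique sink $\Pi$.

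In the first case, the stabilizer fixes a point of $\partial\Gamma$, so it is cyclic.

In the second case, $p$ lies in none of the sets $W_x$ of $\Pi$. For each triangle, $p$ then lies between the arcs belonging to exactly one of its edges. These edges point consistently toward an end of the tree dual to the Farey tessellation. The pants group acts freely on this tree, so the stabilizer is again cyclic.

Both cases contradict the choice of $p$. This proves Proposition 7.1. ∎

## 8. Proof of the Deformation Theorem

Let $\rho$ be a non-geometric action satisfying the hypotheses of the Deformation Theorem or of Theorem 1.1. It is minimal and has no invariant probability measure. By Proposition 3.1, it suffices to make the translation number of some curve vary along a path from $\rho$. Suppose that this is impossible.

Some curve has rational rotation number. Indeed, suppose that a curve $a$ has irrational rotation number, and conjugate it topologically to a rotation. The group $\Gamma$ is generated by $a$ and the based simple loops $b$ crossing it once. So some such $b$ is not a rotation in this coordinate. Then some curve $a^nb$ has a fixed point.

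No curve $a$ acts with finite order. Otherwise we could conjugate it smoothly to a rotation and replace a dual curve $b$ by $bR_t$. So a curve with rational rotation number has only periodic points of finite multiplicity. This property survives small deformations and thin regluings about generic leaves.

It remains to reach a minimal action with a handle by such moves, for this contradicts Proposition 7.1. If $\rho$ is faithful and analytic, or satisfies the hypotheses of Theorem 1.1, then it is expanding and topologically free. In this case Proposition 5.3 applies.

Suppose then that $\rho$ is analytic and not faithful. A generic leaf is the regular cover of $\Sigma$ corresponding to $\ker\rho$. If it is not planar, it contains a handle.

If it is planar, Maskit's planarity theorem [Ms] says that $\ker\rho$ contains a power of an essential simple closed curve $c$. By the above, $c$ separates. The Euler number of $\rho$ is the sum of the rational Euler numbers of the two closed orbifolds obtained by coning off the sides of $c$. One of these is nonzero, so by (An) that side acts minimally.

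Apply Lemma 5.2 to a closed lift of a power of $c$ in a generic leaf. The regluing does not change the minimal side, so the resulting action is minimal. This proves the Deformation Theorem and Theorem 1.1. ∎

*Proof of the Component Count.* By the Deformation Theorem and [Go], the non-geometric analytic actions with Euler number $e$ lie in one path component. Möbius actions show that this component occurs.

Geometric actions exist only when $k=(2g-2)/|e|$ is an integer. The analytic ones are minimal, hence topologically conjugate to lattices, and hence locally discrete. By (An), they are analytically conjugate to $k$-fold lifts of Fuchsian actions. These lifts form $k^{2g}$ path connected families. By [M1], the families lie in distinct components, none of which contains a non-geometric action. ∎
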